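\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bG}{\mathbf{G}}
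\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\gch}{gch}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cosupp}{cosupp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}

\title{Positivity of Macdonald--Koornwinder polynomials\\ with six parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a positivity theorem for Macdonald--Koornwinder polynomials in which all six parameters are independent. After multiplication by an explicit infinite product, every symmetric polynomial is a nonnegative combination of symplectic characters. A similar product makes every nonsymmetric polynomial a nonnegative combination of monomials. We realize the polynomials as Euler characteristics of complexes of modules over a Lie superalgebra. We then show that the cohomology of an odd abelian subalgebra with coefficients in these complexes lies on one diagonal.
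\end{abstract}

\section*{Introduction}
Macdonald polynomials at $t=0$ and $t=\infty$ are closely tied to representations of affine Lie algebras. By Sanderson \cite{San} and Ion \cite{Ion}, the first specialization gives characters of level one Demazure modules. By Cherednik and Kato \cite{CK}, the second one, divided by a norm, gives characters of Demazure slices. Chihara \cite{Chi} proved the latter result in type $A_{2l}^{(2)}$, where the relevant polynomials are degenerations of the six-parameter family of Koornwinder \cite{Koo} and Sahi \cite{Sah}. Other degenerations of this family are related to crystals in \cite{GILL}.

One would like the whole family to consist of characters. This cannot hold literally, because negative coefficients appear. In type $A$ they are removed by a plethystic substitution, by the theorem of Haiman \cite{Hai}. For reduced root systems with equal parameters, Khoroshkin \cite{Kho} and Kato--Khoroshkin--Makedonskyi \cite{KKM} keep the signs and use complexes of modules over a Lie superalgebra. Recently Arthamonov--Khoroshkin--Makedonskyi--Sarafannikov \cite{AKMS} obtained the double affine Hecke algebra of type $C^\vee C_l$, with all its parameters, from another Lie superalgebra. These constructions compute Euler characteristics. To extract positivity from them one needs a vanishing theorem.

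In this paper we prove such a vanishing theorem, and hence positivity, for the six-parameter family. Let $P=\Z^l$ be the weight lattice of $Sp_{2l}$, let $P_+$ be the set of dominant weights, and let $\chi_\mu$ $(\mu\in P_+)$ be the irreducible characters. Let $P_\la$ and $E_\la$ be the monic symmetric and nonsymmetric Macdonald--Koornwinder polynomials with parameters $q,t$ and Askey--Wilson parameters
$$(a,\,-b,\,c,\,-d).$$
These are the usual signs of the Hecke algebra theory: the Hecke parameters are $t$, $ab$ and $cd/q$. Put $\A=\Z[\![q,t,a,b,c,d]\!]$, and let $\A_+$ be the set of series with nonnegative coefficients. We write $(u)_\infty=\prod_{k\ge0}(1-q^ku)$. Several arguments, or a sign $\pm$, indicate a product. We set
\begin{align*}
\Theta&=\frac{1}{(t)_\infty^{l-1}}\prod_{i}\frac1{(ax_i^{\pm1},cx_i^{\pm1})_\infty}\prod_{i<j}\frac1{(tx_i^{\pm1}x_j^{\pm1})_\infty},\\
\Theta_+&=\prod_{i}\frac1{(ax_i,qax_i^{-1},cx_i^{\pm1})_\infty}\prod_{i<j}\frac1{(tx_ix_j^{\pm1},qtx_i^{-1}x_j^{\pm1})_\infty}.
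\end{align*}
Let $\pi_\la\in\Z_+[t,ab]$ be the Poincar\'e polynomial of the stabilizer of $\la$ in the Weyl group $W$ (see \S\ref{notation}).

\begin{thmA}[=Theorem \ref{symmetric positivity}]
For each $\la\in P_+$, the coefficient of every $\chi_\mu$ in each of the series
$$P_\la\,\Theta\qquad\text{and}\qquad(1-t)^{l-1}\pi_\la\,P_\la\,\Theta$$
belongs to $\A_+$.
\end{thmA}

For example, if $l=1$, then
$$P_1=\chi_1+\frac{(b+d)(1-ac)-(a+c)(1-bd)}{1-abcd}.$$
Writing $h_m=\sum_{i=0}^ma^ic^{m-i}$, the coefficient of $\chi_m$ in $P_1\Theta$ at $q=0$ is
$$h_{m-1}+\frac{b+d+(a+c)bd}{1-abcd}\,h_m.$$

Let $\star$ be the involution that inverts the variables $x_i$ and the six parameters.

\begin{thmB}[=Corollary \ref{nonsymmetric positivity}]
For each $\la\in P$, the coefficient of every monomial $x^\mu$ in $E_\la\Theta_+$ and in $E_\la^\star\Theta_+$ belongs to $\A_+$.
\end{thmB}

These theorems join two known kinds of positivity. At $t=a=b=c=0$ and $d=q^{1/2}$ we have $\Theta_+=1$. There $E_\la$ and $E^\star_\la$ become, up to conventions, the polynomials that describe Demazure modules and Demazure slices of type $A_{2l}^{(2)}$ in \cite{Ion,Chi}. At $q=b=c=d=0$, the second series of Theorem A is the Euler characteristic of a dominant line bundle on the exotic Springer resolution of Kato \cite{Kat}. Its higher cohomology vanishes by \cite{Nan}. In contrast to Haiman's theorem, our coefficients are power series, and we make no claim about integral forms.

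Theorems A and B come from a statement about the Lie superalgebra of \cite[Example 4.26]{AKMS}. Its even part is the loop algebra of $\mathfrak{sp}_{2l}$, and its odd part has one summand for each of $t,a,b,c,d$. Let $\bB\subset\bG$ be the associated Iwahori and current supergroups.

\begin{thmC}[=Theorem \ref{purity}+Theorem \ref{filtration}]
There are complexes $\cE_\la$, $\cE_\la^\star$ of $\bB$-modules and $\cP_\la$ of $\bG$-modules whose graded Euler characteristics are $E_\la$, $E_\la^\star$ and $P_\la$. Let $M$ be one of them, and let $\fa$ be the part of the acting Lie superalgebra that belongs to $t,a,c$. Then $H^i(\fa,M)$ is homogeneous of total degree $i$ in $t,a,c$, for every $i\in\Z$.
\end{thmC}

Thus $P_\la\Theta$ is the character of an equivariant module over $\mathrm{Sym}(\fa^\vee)$, the coordinate ring of the arc space of Kato's exotic representation. Chihara's duality between Demazure slices and Demazure modules also has a six-parameter form. Unlike Theorem C it is formal, and follows as in \cite{Kho}.

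\begin{thmD}[=Theorem \ref{duality}]
There are complexes $\D^\la$ $(\la\in P)$ of $\bB$-modules that are dual to the $\cE_\mu$ with respect to $\Ext$. The graded Euler characteristic of $\D^\la$ is $E^\star_\la$ divided by the norm of $E_\la$.
\end{thmD}

To prove Theorem C, we attach a complex to every Euclidean ball that has $\la$ on its boundary, and let the ball grow to a half space. The main step shows that each lattice point entering the ball changes the complex on only two adjacent diagonals. Induction from the empty ball then gives vanishing on one side of the main diagonal. Comparison with the half space gives vanishing on the other side.

Several ingredients have earlier sources. Ordering weights by length goes back to van der Kallen \cite{vdK}, and moving a region through the weight lattice is familiar from \cite{HS}. Orthogonalization in the derived category is taken from \cite{Kho}. Our wall-crossing functors are variants, with a real parameter, of the Hecke functors of \cite{KKM,AKMS}. The main step is a cohomological counterpart of the alcove walk formulas of \cite{RY,OS}.

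The paper has three sections. Section one fixes notation and sets up the derived categories. Section two treats the nonsymmetric case and proves Theorems B and D and the nonsymmetric part of Theorem C. Section three passes to the current supergroup, completes Theorem C and proves Theorem A.

\section{Preliminaries}
Our references are \cite{Mac} for orthogonal polynomials and \cite{Jan} for induction and cohomology of group schemes. The ground field is $\C$.

\subsection{Notations}\label{notation}
Let $\ep_1,\dots,\ep_l$ be the standard orthonormal basis of $\R^l\supset P$, and put $x_i=x^{\ep_i}$. The root system $R$ of $G=Sp_{2l}$ has the positive short roots $\ep_i\pm\ep_j$ $(i<j)$ and the positive long roots $2\ep_i$. Let $\rho$ be half the sum of the positive roots, and put $\langle y,\al^\vee\rangle=2(y|\al)/(\al|\al)$. We call $y\in\R^l$ \emph{regular} if $\langle y,\al^\vee\rangle\notin\frac12\Z$ for all $\al\in R$. The simple $G$-module with highest weight $\la$ is $V(\la)$.

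For $w\in W$, let $\ell'(w)$ and $\ell''(w)$ be the numbers of short and long positive roots $\al$ with $(\al|w\rho)<0$. Their sum is the length $\ell(w)$. For $\la\in P_+$ we set
$$\pi_\la=\sum_{w\la=\la}t^{\ell'(w)}(ab)^{\ell''(w)}.$$
For $y\in\R^l$ and $\la\in P$ we set
$$\Omega(y,\la)=\{\mu\in P\mid\ |\mu-y|<|\la-y|\}.$$

\subsection{Macdonald--Koornwinder polynomials}\label{polynomials}
Put $\kappa=(q)_\infty^l/(t)_\infty^{l-1}$. The products below are expanded as power series in the six parameters, and $\ct$ is the constant term in $x$.

\subsubsection{Nonsymmetric case}
The weight function is
$$\cC=\kappa\,\Theta_+\prod_i\frac{(x_i^2,qx_i^{-2})_\infty}{(-bx_i,-qbx_i^{-1},-dx_i^{\pm1})_\infty}\prod_{i<j}(x_ix_j^{\pm1},qx_i^{-1}x_j^{\pm1})_\infty.$$
We use two standard properties of $E_\la$ (\cite[\S\S5.1--5.2]{Mac}; see also \cite{Sah,Sto}).
\begin{itemize}
\item[(E1)] $E_\la-x^\la$ is a combination of monomials $x^\mu$ such that either $|\mu|<|\la|$, or $\mu\in W\la$ and $\mu-\la$ is a nonzero sum of positive roots.
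\item[(E2)] $\ct(E_\la E_\mu^\star\cC)=0$ for $\la\ne\mu$.
\end{itemize}
Fix a strictly dominant $\rho'\in\R^l$ whose coordinates are linearly independent over $\mathbb Q$. Write $\mu\prec\la$ if $|\mu|<|\la|$, or if $|\mu|=|\la|$ and $(\mu|\rho')>(\la|\rho')$. This is a total order. The set $\Omega_\la=\{\mu\mid\mu\prec\la\}$ satisfies
\begin{equation}\label{small center}
\Omega_\la=\Omega(s\rho',\la),\qquad-\Omega_\la=\Omega(-s\rho',-\la)\qquad\text{for small }s>0.
\end{equation}

\begin{lem}\label{gram}
Let $\Omega\subset P$ be finite and $\la\notin\Omega$. There is a unique $E(\Omega,\la)\in x^\la+\sum_{\mu\in\Omega}\A x^\mu$ such that no $x^\mu$ with $\mu\in\Omega$ occurs in $E(\Omega,\la)\,\cC$. We have $E_\la=E(\Omega_\la,\la)$ and $E_\la^\star=E(-\Omega_\la,-\la)$.
\end{lem}
\begin{proof}
When all parameters vanish, $\cC$ becomes $\prod_{\al>0}(1-x^\al)$, and the matrix $(\ct(x^{\nu-\mu}\cC))_{\mu,\nu\in\Omega}$ becomes unitriangular. So this matrix is invertible over $\A$. This gives existence, and uniqueness even over the fraction field. By (E1), each $x^\mu$ with $\mu\prec\la$ is a combination of the $E_\nu$ with $\nu\prec\la$. Hence (E2) gives $\ct(E_\la x^{-\mu}\cC)=0=\ct(x^\mu E_\la^\star\cC)$.
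\end{proof}

\subsubsection{Symmetric case}
The weight function is
$$\Delta=\kappa\prod_i\frac{(x_i^{\pm2})_\infty}{(ax_i^{\pm1},-bx_i^{\pm1},cx_i^{\pm1},-dx_i^{\pm1})_\infty}\prod_{i<j}\frac{(x_i^{\pm1}x_j^{\pm1})_\infty}{(tx_i^{\pm1}x_j^{\pm1})_\infty}.$$
By \cite{Koo}, the $P_\la$ are unitriangular for the dominance order and pairwise orthogonal for $\ct(fg\Delta)$. Hence
\begin{equation}\label{symmetric characterization}
P_\la\in\chi_\la+\sum_{|\mu|<|\la|}\A\chi_\mu,\qquad\ct(P_\la\chi_\mu\Delta)=0\quad(|\mu|<|\la|).
\end{equation}
Indeed, the Gram matrix of the $\chi_\mu$, divided by $|W|$, becomes the identity when all parameters vanish. So the coefficients lie in $\A$, and \eqref{symmetric characterization} determines $P_\la$.

\subsection{The Lie superalgebra of type $C^\vee C_l$}
Let $V=\C^{2l}$, and let $V'$ be the kernel of the symplectic form $\Lambda^2V\to\C$. The weights of $V'$ are the short roots, and $0$ with multiplicity $l-1$. Let $\g$ be the Lie superalgebra with even part $\mathfrak{sp}_{2l}[z^{\pm1}]$ and abelian odd part $N_t\oplus N_a\oplus N_b\oplus N_c\oplus N_d$, where
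$$N_t=V'[z^{\pm1}],\qquad N_a=N_b=V[z^{\pm1}],\qquad N_c=N_d=z^{1/2}V[z^{\pm1}].$$
We put $N'=N_t\oplus N_a\oplus N_c$. We grade $\g$ by
$$\Gamma=P\oplus\tfrac12\Z\delta\oplus\bigoplus_{u\in\{t,a,b,c,d\}}\Z\tau_u.$$
If $v$ has weight $\mu\in P$, then $vz^k$ has weight $\mu-k\delta$ in the even part and $\mu-k\delta-\tau_u$ in $N_u$. For $\ga=\mu+k\delta+\sum m_u\tau_u$ and $p\in\R^l$, we set
$$\bar\ga=\mu,\quad\ga(p)=(\mu|p)+k,\quad\deg_p\ga=\ga(p)+\sum_um_u,\quad\omega(\ga)=m_t+m_a+m_c,$$
$$X^\ga=x^\mu q^k\,t^{m_t}a^{m_a}b^{m_b}(q^{-1/2}c)^{m_c}(q^{-1/2}d)^{m_d}.$$
A \emph{real root} is an element $\al\in R+\Z\delta$, and we write $\al^\vee$ for $\bar\al^\vee$. The hyperplanes $\al(p)=0$ are the \emph{walls}. They cut $\R^l$ into open alcoves, one of which is $A_0=\{\frac12>p_1>\dots>p_l>0\}$.

Let $T$ be the torus with character group $\Gamma$, and let $p\in\mathbb Q^l$. Let $L_p$ be the connected reductive group with maximal torus $T$ whose roots are the real roots vanishing at $p$. Let $\fu_p\subset\g$ be the sum of the weight spaces with $\ga(p)\le0$ and $\deg_p\ga<0$. We define the affine supergroup scheme $\bG_p$ as the semidirect product of $L_p$ and the prounipotent supergroup of $\fu_p$.

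We choose a rational point $p$ in each alcove $A$. For it we write $\bB_A=\bG_p$ and $\n_A=\fu_p$; here $L_p=T$. We put $\bB=\bB_{A_0}$ and $\bG=\bG_0$. The group $L_0$ is the product of $G$ and a torus.

Let $\Gamma_p$ be the monoid generated by the weights of the restricted dual $\fu_p^\vee$. It has finitely many elements of bounded degree $\deg_p$. For the point chosen in $A$ we write $\Gamma_A$. Then
\begin{equation}\label{cone}
\ga(p')\ge0\qquad(\ga\in\Gamma_A,\ p'\in A).
\end{equation}

\subsection{Representations and graded characters}
A module is a rational supermodule; parities will play no role. In this subsection $p$ is either $0$ or the chosen point of an alcove, and degree means $\deg_p$.

For a complex $M$ of $\bG_p$-modules, the vectors of degree at most $m$ form a subcomplex $M_{\le m}$. Let $\cD_p$, also written $\cD_A$, be the full subcategory of the unbounded derived category formed by those $M$ for which every $H^\bullet(M_{\le m})$ is finite dimensional. Each step of the filtration $M_{\le m}$ is a complex of $L_p$-modules, so it is isomorphic to its cohomology.

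For a graded subalgebra $\fa\subset\fu_p$, the cohomology $H^\bullet(\fa,M)$ is computed by the Chevalley--Eilenberg complex built on $\fa^\vee$. Its part of degree at most $m$ depends only on $M_{\le m}$. We use this as the definition when $M$ is unbounded. The functor $M\mapsto M_{\le m}$ is exact and right adjoint to an exact inclusion. So for a simple module $S$ we have
\begin{equation}\label{ext}
\Ext^\bullet(S,M)=\Ext^\bullet(S,M_{\le\deg S})=\Hom_{L_p}(S,H^\bullet(\fu_p,M)).
\end{equation}

\begin{defi}
A cohomology class of cohomological degree $i$ and weight $\ga$ has \emph{diagonal degree} $i-\omega(\ga)$. The graded character of $M$ is
$$\gch M=\sum_{i,\ga}(-1)^{i-\omega(\ga)}\dim H^i(M)_\ga\,X^\ga.$$
\end{defi}

In the Chevalley--Eilenberg complex, the generators dual to $N'$ are polynomial of diagonal degree $0$. Those dual to $N_b\oplus N_d$ are polynomial of diagonal degree $1$. Those dual to the even part are exterior of diagonal degree $1$. Listing their weights gives
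\begin{equation}\label{euler}
\gch H^\bullet(\n_{A_0},M)=\cC\cdot\gch M,\qquad\gch H^\bullet(\fu_0,M)=\frac{\Delta\cdot\gch M}{\prod_{\al\in R}(1-x^\al)}.
\end{equation}

A simple $\bG_p$-module is a simple $L_p$-module with some highest weight $\ga$, and we call $\bar\ga$ its \emph{label}. Let $\supp M$ be the set of labels that occur in $H^\bullet(M)$. Let $\cosupp M$ be the set of labels that occur in $H^\bullet(\fu_p,M)$.

\begin{prop}[cf.\ \cite{Kho}]\label{projection}
For each $\Omega\subset P$ there are a triangulated endofunctor $\Pi_\Omega$ of $\cD_p$ and a natural morphism $M\to\Pi_\Omega M$ with the following properties.
\begin{itemize}
\item[$(1)$] The cone of $M\to\Pi_\Omega M$ has support in $\Omega$, and $\cosupp\Pi_\Omega M$ is disjoint from $\Omega$. These conditions characterize $\Pi_\Omega M$.
\item[$(2)$] Let $S$ be simple with label outside $\Omega$. Each weight in the cohomology of the cone of $S\to\Pi_\Omega S$ is the sum of a weight of $S$ and a nonzero element of $\Gamma_p$. For fixed $S$ and $m$, the object $(\Pi_\Omega S)_{\le m}$ depends only on the intersection of $\Omega$ with a fixed finite set.
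\item[$(3)$] Suppose $\cosupp M\cap\Omega=\emptyset$. Write the part of $H^\bullet(M)$ with labels outside $\Omega$ as a sum $\bigoplus_jS_j[-i_j]$ of shifted simple $L_p$-modules. Then for every $m$ there is a morphism $M^{(m)}\to M$ which is an isomorphism in degrees at most $m$, where $M^{(m)}$ is an iterated extension of the $\Pi_\Omega S_j[-i_j]$ with $\deg S_j\le m$. If the sum is finite, then $M^{(m)}\cong M$ for large $m$.
\end{itemize}
\end{prop}
In the situation of (3), we say that $M$ is \emph{filtered} by the $\Pi_\Omega S_j[-i_j]$.

\begin{proof}
Suppose $\supp M'\subset\Omega$ and $\cosupp M''\cap\Omega=\emptyset$. Then $\Ext^\bullet(M',M'')=0$, by \eqref{ext} and because $M'$ is the homotopy colimit of the $M'_{\le m}$. So it suffices to construct a morphism as in (1) for each $M$. Uniqueness, functoriality and exactness then follow as for any semiorthogonal decomposition.

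Put $M_0=M$. Given $M_j$, consider the part of $H^\bullet(\fu_p,M_j)$ with labels in $\Omega$. If it is zero we stop. Otherwise let $m_j$ be its smallest degree, and let $Z_j$ be its finite dimensional component of that degree. By \eqref{ext} there is a canonical morphism $Z_j\to M_j$, and we let $M_{j+1}$ be its cone. The space $H^\bullet(\fu_p,Z_j)$ consists of $Z_j$ and classes of larger degree. Hence $m_{j+1}>m_j$. The sequence $M_j$ is therefore eventually constant in each bounded range of degrees, and its homotopy colimit satisfies (1).

The construction shows that $\Pi_\Omega$ preserves lower bounds for the degree of the cohomology. If $M=S$ is as in (2), then $m_0>\deg S$, and all weights that occur lie in the sum of $\Gamma_p$ and the weights of $S$. Only finitely many of these have degree at most $m$. This proves (2).

For (3), take $M^{(m)}=\Pi_\Omega(M_{\le m})$ with its morphism to $\Pi_\Omega M=M$. The cone is $\Pi_\Omega(M/M_{\le m})$, which lives in degrees greater than $m$. Since $\Pi_\Omega$ kills objects with support in $\Omega$, both assertions follow.
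\end{proof}

\section{Koornwinder complexes}
\subsection{Definition and characters}
\begin{defi}
For an alcove $A$, $y\in\R^l$ and $\la\in P$, we set
$$\cE_A(y,\la)=\Pi_{\Omega(y,\la)}\C_\la\in\cD_A.$$
We omit $A$ if $A=A_0$. We also set $\cE_\la=\Pi_{\Omega_\la}\C_\la$ and $\cE^\star_\la=\Pi_{-\Omega_\la}\C_{-\la}$ in $\cD_{A_0}$.
\end{defi}
By \eqref{small center}, both $\cE_\la$ and $\cE_\la^\star$ are among the $\cE(y,\mu)$.

\begin{prop}\label{character}
We have $\gch\cE(y,\la)=E(\Omega(y,\la),\la)$. In particular $\gch\cE_\la=E_\la$ and $\gch\cE_\la^\star=E_\la^\star$.
\end{prop}
\begin{proof}
For $\ga\in\Gamma_{A_0}$, the exponents of the six parameters in $X^\ga$ are nonnegative integers. So the assertion follows from Proposition \ref{projection} (1), (2), formula \eqref{euler} and Lemma \ref{gram}.
\end{proof}

\subsection{Wall-crossing functors}
Let $A$ and $A'$ be adjacent alcoves. Let $\al$ be the real root that is positive on $A$ and negative on $A'$. Choose a rational point $p_0$ in the relative interior of their common face, and put $\bQ=\bG_{p_0}$. This group contains $\bB_A$ and $\bB_{A'}=\dot s\bB_A\dot s^{-1}$, where $\dot s\in L_{p_0}$ represents the reflection in $\al$.

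Write $\bQ=Q\ltimes N_\bQ$ and $\bB_A=B_A\ltimes N_A$, where $Q,B_A$ are even and $N_\bQ,N_A$ are odd vector groups. Then $Q/B_A=\mathbb P^1$, and we call $\infty$ the point $\dot sB_A$. The space $N_\bQ/N_A$ has a basis of weights $\al/r-\tau_u$ $(u\in J)$, where $r=|J|$ and
$$J=\begin{cases}\{t\}&(\bar\al\text{ is short}),\\
\{a,b\}&(\bar\al\text{ is long and }\al-\bar\al\in2\Z\delta),\\
\{c,d\}&(\bar\al\text{ is long and }\al-\bar\al\notin2\Z\delta).\end{cases}$$
For $I\subset J$ put $\tau_I=\sum_{u\in I}\tau_u$. Our choice of $N'$ ensures that
\begin{equation}\label{balance}
\omega(\tau_I)\in\{0,1\}\quad(I\subset J),\qquad\omega(\tau_J)=1.
\end{equation}

Write a point of $\bQ$ as $g\nu$ with $g\in Q$ and $\nu\in N_\bQ$. Let $\theta_u$ $(u\in J)$ be the coordinates of $\nu$ modulo $N_A$, and put $\theta_I=\prod_{u\in I}\theta_u$. Some weight $\pm\ep_i$ pairs to $1$ with $\al^\vee$, so $L_{p_0}$ has a two-dimensional simple module. It has a matrix coefficient $f$ whose divisor on $Q$ is $\dot sB_A$. The function $f$ is a semi-invariant for $\bB_{A'}$ acting on the left and $\bB_A$ acting on the right. The ideal $\fm=(f,\theta_u\mid u\in J)$ of $\C[\bQ]$ defines $\dot s\bB_A=\bB_{A'}\dot s$, so it is stable under both actions.

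Let $y$ be regular and put $\xi=\langle y,\al^\vee\rangle$. Let $\cK_\xi$ be the $\C[\bQ]$-submodule of $\C[\bQ][f^{-1}]$ generated by
$$f^m\theta_I\qquad(m\in\Z,\ I\subset J,\ m+|I|/r>\xi).$$
Let $\xi'$ be the least element of $\frac1r\Z$ above $\xi$. Then
\begin{equation}\label{intrinsic}
\cK_\xi=\begin{cases}f^{\xi'-1/r}\,\fm&(\xi'-1/r\in\Z),\\
\{\phi\mid\fm\phi\subset f^{\xi'}\C[\bQ]\}&(r=2,\ \xi'\in\Z).\end{cases}
\end{equation}
Hence $\cK_\xi$ is a $\bB_{A'}\times\bB_A$-module.

\begin{defi}
The \emph{wall-crossing functor} $F=F^y_{A'A}$ is the right derived functor of $M\mapsto(\cK_\xi\otimes M)^{\bB_A}$, from $\bB_A$-modules to $\bB_{A'}$-modules.
\end{defi}

\begin{lem}\label{rank one}
Let $\ga\in\Gamma$ and $e=\langle\bar\ga-y,\al^\vee\rangle$. For $k\in\Z$ and $I\subset J$ put $j=k+|I|/r$. Then $H^\bullet(F\C_\ga)$ has a basis of vectors of weight $\ga-j\al+\tau_I$, indexed by the pairs $(k,I)$ with
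$$k\ge0,\ j<e\quad\text{for }H^0,\qquad k<0,\ j>e\quad\text{for }H^1.$$
Exactly one of these vectors has label $\bar\ga$. It has weight $\ga$ in $H^0$ if $e>0$, and weight $\ga+\tau_J$ in $H^1$ if $e<0$. All the other labels lie in $\Omega(y,\bar\ga)$.
\end{lem}
\begin{proof}
Let $m_I$ be the least integer with $m_I+|I|/r>\xi$. The module $\cK_\xi$ is cofree over $N_A$, with invariants $\bigoplus_If^{m_I}\C[Q]\theta_I$. The function $\theta_I$ is invariant under the left action of $Q$, and $B_A$ acts on it from the right by the character $\tau_I-|I|\al/r$. So, as graded spaces,
$$H^\bullet(F\C_\ga)=\bigoplus_IH^\bullet\bigl(\mathbb P^1,\ \mathcal L(\ga+\tau_I-|I|\al/r)(-m_I\infty)\bigr),$$
where $\mathcal L(\ga')$ is the line bundle of degree $\langle\bar\ga',\al^\vee\rangle$ induced from $\C_{\ga'}$.

Let $\zeta$ be the coordinate of weight $-\al$ on $\mathbb P^1\setminus\{\infty\}$. In the summand indexed by $I$, the section $\zeta^k$ has weight $\ga-j\al+\tau_I$. Its order at $\infty$ is $\langle\bar\ga,\al^\vee\rangle-2|I|/r-k$, and this is at least $m_I$ exactly when $j<e$. Also $j\ne e$, because $y$ is regular. The \v Cech complex of the two standard charts now gives the basis.

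If $k\ge0$, then $j\ge0$, with equality only for $(0,\emptyset)$. If $k<0$, then $j\le0$, with equality only for $(-1,J)$. So exactly one basis vector has $j=0$, and for the others $j$ lies strictly between $0$ and $e$. The last assertion follows from
$$|\bar\ga-j\bar\al-y|^2-|\bar\ga-y|^2=|\bar\al|^2\,j(j-e).\qedhere$$
\end{proof}

We write the vector with label $\bar\ga$ as $\C_\ga\otimes\sigma_{\bar\ga}$, where $\sigma_{\bar\ga}$ is $\C$ or $\C_{\tau_J}[-1]$. By \eqref{balance}, \emph{tensoring with $\sigma_{\bar\ga}$ changes neither the diagonal degree nor the coefficient of $\delta$}.

By Lemma \ref{rank one}, $F$ has cohomological dimension one. So it is defined on unbounded complexes and commutes with direct sums. For $M\in\cD_A$, the filtration $M_{\le m}$ shows that
\begin{equation}\label{subquotient}
H^\bullet(FM)\text{ is a subquotient of }\bigoplus_{i,\ga}H^\bullet(F\C_\ga)[-i]^{\oplus\dim H^i(M)_\ga}.
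\end{equation}
Suppose that $\supp M$ is finite. Then $\supp FM$ is finite, and on the weights in \eqref{subquotient} the functions $\deg_p$ for different $p$ differ by bounded amounts. Since $\deg_{p_0}(\ga-j\al+\tau_I)\ge\deg_{p_0}\ga$, we get $FM\in\cD_{A'}$. For the same reason $F(M_{\le m})\to FM$ is an isomorphism in any given range of degrees when $m$ is large.

\begin{prop}\label{transport}
For regular $y$ we have $F^y_{A'A}\,\cE_A(y,\la)\cong\cE_{A'}(y,\la)\otimes\sigma_\la$.
\end{prop}
\begin{proof}
Put $\Omega=\Omega(y,\la)$ and $M=\cE_A(y,\la)$. By Lemma \ref{rank one} and \eqref{subquotient}, the cone of $F\C_\la\to FM$ has support in $\Omega$. So the part of $H^\bullet(FM)$ with labels outside $\Omega$ is $\C_\la\otimes\sigma_\la$. By Proposition \ref{projection} (3), it remains to show that $\cosupp FM\cap\Omega=\emptyset$.

Inversion on $\bQ$ exchanges the left and right actions. By \eqref{intrinsic}, it carries $\cK_\xi$ to the module with the same index $\xi$ for the reversed pair of alcoves. The root of the reversed pair is $-\al$, and $\xi=\langle-y,-\al^\vee\rangle$. We compute the cohomology of $\bB_{A'}\times\bB_A$ with coefficients in $\C_{-\ga}\otimes\cK_\xi\otimes M$ in the two possible orders, and obtain
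$$\Ext^\bullet(\C_\ga,FM)\cong H^\bullet\bigl(\bB_A,\ F^{-y}_{AA'}\C_{-\ga}\otimes M\bigr).$$
Neither side changes when $M$ is replaced by $M_{\le m}$ with $m$ large, so only bounded complexes are needed here.

Let $\bar\ga\in\Omega$. By Lemma \ref{rank one}, $F^{-y}_{AA'}\C_{-\ga}$ is a finite iterated extension of shifts of modules $\C_{-\ga'}$ with $|\bar\ga'-y|\le|\bar\ga-y|$. Each such $\bar\ga'$ lies in $\Omega$. Hence $H^\bullet(\bB_A,\C_{-\ga'}\otimes M)=\Ext^\bullet(\C_{\ga'},M)=0$, and the right side vanishes.
\end{proof}

\subsection{The outermost weight spaces}
The next proposition is the main step of the paper.

\begin{prop}\label{two diagonals}
Let $y$ be regular, and let $\mu$ be a point of $\Omega(y,\la)$ at maximal distance from $y$. For every alcove $A$, the part $U_A$ of $H^\bullet(\cE_A(y,\la))$ with label $\mu$ lies in diagonal degrees $-1$ and $0$.
\end{prop}
\begin{proof}
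Fix $n\in\frac12\Z$. Call an alcove $A$ \emph{bad} if $U_A$ contains a nonzero homogeneous class whose diagonal degree is not $-1$ or $0$ and whose weight has $\delta$-coefficient $n$. We must show that no alcove is bad.

Let $A,A',\al$ be as in the previous subsection, and assume $(\bar\al|\la-\mu)>0$. We claim that if $A'$ is bad, then so is $A$. Let $M'$ be the cone of $\C_\la\to\cE_A(y,\la)$. Apply $F$ to this triangle and take the parts with label $\mu$. By Proposition \ref{transport} we obtain an exact sequence
$$H^\bullet(F\C_\la)_\mu\longrightarrow U_{A'}\otimes\sigma_\la\longrightarrow H^\bullet(FM')_\mu.$$
A basis vector of the left term satisfies $\mu=\la-j\bar\al$. Our assumption gives $j>0$, so the vector lies in $H^0$. Its diagonal degree is $-\omega(\tau_I)$, which is $-1$ or $0$ by \eqref{balance}.

For the right term, note that every $\nu\in\supp M'$ satisfies $|\nu-y|\le|\mu-y|$, so that $\mu\notin\Omega(y,\nu)$. By Lemma \ref{rank one} and \eqref{subquotient}, the right term is a subquotient of $U_A\otimes\sigma_\mu$. Since $\sigma_\la$ and $\sigma_\mu$ change neither diagonal degrees nor $\delta$-coefficients, the claim follows.

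Now suppose that some alcove is bad. Choose a point $p$ in it such that the ray $p(s)=p+s(\la-\mu)$, $s\ge0$, never meets two walls at once. When the ray passes from an alcove $A'$ to an alcove $A$, the root $\al$ changes from negative to positive, so $(\bar\al|\la-\mu)>0$. By the claim, every alcove met by the ray is bad. On the other hand, every weight $\ga$ of $U_A$ satisfies $\ga-\la\in\Gamma_A$. So \eqref{cone} gives
$$n\ge(\la-\mu\,|\,p(s))$$
for arbitrarily large $s$. This is impossible.
\end{proof}

\subsection{The vanishing theorem}
We first describe the growing balls.

\begin{lem}\label{balls}
Let $y\in\R^l$ and $\la\in P$. There are a vector $v\in\R^l$, orthogonal to no nonzero element of $P$, and a numbering $\mu_1,\mu_2,\dots$ of
$$\Omega^\infty=\{\mu\in P\mid(\mu-\la|v)>0\}$$
such that the sets $\Omega^k=\{\mu_1,\dots,\mu_k\}$ have the following properties.
\begin{itemize}
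\item[$(1)$] $\Omega(y,\la)=\Omega^k$ for some $k\ge0$.
\item[$(2)$] For $k\ge1$ there is $y_k'$ with $\Omega^{k-1}=\Omega(y_k',\la)=\Omega(y_k',\mu_k)$.
\item[$(3)$] For $k\ge1$ there is a regular $y_k$ such that $\Omega^k=\Omega(y_k,\la)$ and $\mu_k$ is the point of $\Omega^k$ farthest from $y_k$.
\end{itemize}
\end{lem}
\begin{proof}
For $\mu\ne\la$ put $\mu^\circ=2(\mu-\la)/|\mu-\la|^2$. Then $\mu\in\Omega(\la+v,\la)$ if and only if $(\mu^\circ|v)>1$. The points $\mu^\circ$ are distinct and accumulate only at $0$.

Start with $v=y-\la$. Multiply $v$ by a number slightly less than $1$, so that no $(\mu^\circ|v)$ equals $1$. Then perturb $v$ so that the numbers $(\mu^\circ|v)$ are nonzero and distinct. Neither step changes $\Omega(\la+v,\la)$. Number $\Omega^\infty$ so that $(\mu_k^\circ|v)$ decreases. This gives (1).

Put $y_k'=\la+v/(\mu_k^\circ|v)$. The sphere through $\la$ with center $y_k'$ contains only the lattice points $\la$ and $\mu_k$, and the lattice points inside it form $\Omega^{k-1}$. This gives (2). For (3), take $y_k=y_k'+sv$ with $s>0$ small.
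\end{proof}

Write $\n=\n_{A_0}$. We call a graded subspace $\fa\subset N'\cap\n$ \emph{admissible} if it contains all weight spaces of $N'\cap\n$ with $\bar\ga\ne0$. It is an odd abelian subalgebra, and $H^\bullet(\fa,M)$ is computed by the complex $\mathrm{Sym}(\fa^\vee)\otimes M$. The factor $\mathrm{Sym}(\fa^\vee)$ has diagonal degree $0$.

\begin{lem}\label{half space}
For $\Omega^\infty$ as above and admissible $\fa$, the space $H^\bullet(\fa,\Pi_{\Omega^\infty}\C_\la)$ lies in diagonal degree $0$.
\end{lem}
\begin{proof}
Decompose $\n=\n^{<}\oplus\n^{\ge}$ into subalgebras according to the sign of $(\bar\ga|v)$. Let $M$ be the graded $\n$-module coinduced from the $\n^{\ge}$-module $\C_\la$. As an $\n^<$-module it is $U(\n^<)^\vee\otimes\C_\la$. So it has one vector with label $\la$, and all its other labels lie in $\Omega^\infty$. By Shapiro's lemma $H^\bullet(\n,M)=H^\bullet(\n^\ge,\C_\la)$, which has no label in $\Omega^\infty$. Hence $M\cong\Pi_{\Omega^\infty}\C_\la$.

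By admissibility, the ideal $\fa^<=N'\cap\n^<$ of $\n^<$ is contained in $\fa$. The module $M$ is cofree over $\fa^<$. Its invariants are $U(\n^</\fa^<)^\vee\otimes\C_\la$, and $\omega$ vanishes on their weights. Thus $H^\bullet(\fa,M)$ is computed by $\mathrm{Sym}((\fa/\fa^<)^\vee)\otimes M^{\fa^<}$, which lies in diagonal degree $0$.
\end{proof}

\begin{thm}\label{purity}
For all $y\in\R^l$, $\la\in P$ and admissible $\fa$, the space $H^\bullet(\fa,\cE(y,\la))$ lies in diagonal degree $0$.
\end{thm}
\begin{proof}
Given $(y,\la)$, apply Lemma \ref{balls} and put $\cE^k=\Pi_{\Omega^k}\C_\la$. Since $\cE^k=\Pi_{\Omega^k}\cE^{k-1}$, we have triangles
\begin{equation}\label{step}
\cE^{k-1}\longrightarrow\cE^k\longrightarrow M^k\overset{+1}{\longrightarrow}.
\end{equation}
The cosupport of $M^k$ is disjoint from $\Omega^{k-1}$. The part of $H^\bullet(M^k)$ with labels outside $\Omega^{k-1}$ is the part of $H^\bullet(\cE^k)$ with label $\mu_k$. We apply Proposition \ref{projection} (2), (3) and Proposition \ref{two diagonals} with the center $y_k$. They show that $M^k$ is filtered by objects
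\begin{equation}\label{pieces}
\cE(y_k',\mu_k)\otimes\C_{\ga'-\mu_k}[-i]
\end{equation}
with $\bar\ga'=\mu_k$, $\ i-\omega(\ga')\in\{-1,0\}$ and $\deg\ga'>\deg\la$.

\emph{Positive diagonal degrees.} We show by induction on $|\Omega(y,\la)|$, for all pairs $(y,\la)$ together, that $H^\bullet(\cE(y,\la))$ lies in diagonal degrees at most $0$. If $\Omega(y,\la)$ is empty, then $\cE(y,\la)=\C_\la$. If it has $k\ge1$ elements, then $\cE(y,\la)=\cE^k$, and the induction hypothesis applies to $\cE^{k-1}=\cE(y_k',\la)$ and to $\cE(y_k',\mu_k)$. The assertion follows from \eqref{step} and \eqref{pieces}. Now $H^\bullet(\fa,\cE(y,\la))$ is a subquotient of $\mathrm{Sym}(\fa^\vee)\otimes H^\bullet(\cE(y,\la))$, so it also lies in diagonal degrees at most $0$.

\emph{Negative diagonal degrees.} Suppose that some $H^\bullet(\fa,\cE(y,\la))_\ga$ contains a nonzero class of negative diagonal degree. Then $\ga-\la\in\Gamma_{A_0}$. So we can choose $(y,\la,\ga)$ with $\deg(\ga-\la)$ minimal.

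The part of weight $\ga$ in the $\fa$-cohomology of \eqref{pieces} is a shift of
$$H^\bullet(\fa,\cE(y_k',\mu_k))_{\mu_k+\ga-\ga'}.$$
Since $\deg(\ga-\ga')<\deg(\ga-\la)$, this space has no class of negative diagonal degree. Hence $H^\bullet(\fa,M^k)_\ga$ lies in diagonal degrees at least $-1$, for every $k$. The connecting map of \eqref{step} raises the diagonal degree by one. Therefore
$$H^\bullet(\fa,\cE^{k-1})_\ga\longrightarrow H^\bullet(\fa,\cE^k)_\ga$$
is injective in negative diagonal degrees, and our class stays nonzero for all large $k$. But for large $k$, the objects $\cE^k$ and $\Pi_{\Omega^\infty}\C_\la$ agree in degrees at most $\deg\ga$, by Proposition \ref{projection} (2). This contradicts Lemma \ref{half space}.
\end{proof}

\begin{cor}\label{nonsymmetric positivity}
For all $y$ and $\la$, the coefficients of $E(\Omega(y,\la),\la)\,\Theta_+$ belong to $\A_+$. In particular this holds for $E_\la\Theta_+$ and $E_\la^\star\Theta_+$.
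\end{cor}
\begin{proof}
For the smallest admissible $\fa$ we have $\gch\mathrm{Sym}(\fa^\vee)=\Theta_+$. By Proposition \ref{character}, the series in question is $\gch H^\bullet(\fa,\cE(y,\la))$. By Theorem \ref{purity}, every sign in this graded character is $+1$.
\end{proof}

\begin{remark}
The part of $H^\bullet(\fa,\cE(y,\la))$ with $\omega=0$ is the part of $H^\bullet(\cE(y,\la))$ with $\omega=0$. So this part of the complex is a module, and its character is the specialization $t=a=c=0$. If we also put $b=0$ and $d=q^{1/2}$, then $\cC$ becomes the Weyl--Kac denominator of type $A_{2l}^{(2)}$, which is the weight function of \cite{Chi}.
\end{remark}

\subsection{Extensions between $\D^\la$ and $\cE_\mu$}
Let $I_{-\la}=\ind_T^\bB\C_{-\la}$ be the injective hull of $\C_{-\la}$, and put $\Omega'=-(\Omega_\la\cup\{\la\})$. We define $\D^\la$ by the triangle
$$\D^\la\longrightarrow I_{-\la}\longrightarrow\Pi_{\Omega'}I_{-\la}\overset{+1}{\longrightarrow}.$$

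\begin{thm}\label{duality}
For $\la,\mu\in P$, $i\in\Z$ and $\ga\in\Gamma$ with $\bar\ga=0$, we have
$$\dim\Ext^i(\C_\ga,\D^\la\otimes\cE_\mu)=\delta_{i,0}\,\delta_{\ga,0}\,\delta_{\la,\mu}.$$
Moreover $\gch\D^\la=E_\la^\star/\ct(E_\la E_\la^\star\cC)$.
\end{thm}
\begin{proof}
The filtration $M_{\le m}$ shows that $0\notin\cosupp(M\otimes M')$ whenever $-\supp M$ is disjoint from $\cosupp M'$. If $\la\prec\mu$, this applies to $M=\D^\la$ and $M'=\cE_\mu$, and the extensions vanish.

If $\mu\preceq\la$, it applies to $M=\cE_\mu$ and $M'=\Pi_{\Omega'}I_{-\la}$. So we may replace $\D^\la$ by $I_{-\la}$. By the tensor identity and Shapiro's lemma, the extension group is then $H^i(\cE_\mu)_{\la+\ga}$, which has the stated dimension.

By \eqref{euler} we get $\ct(\gch\D^\la\cdot E_\mu\,\cC)=\delta_{\la,\mu}$. Since $\gch\D^\la$ is a combination of the $E_\nu^\star$ with $\nu\preceq\la$, the last assertion follows from (E2).
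\end{proof}

\section{Koornwinder complexes for the current supergroup}
For $\la\in P_+$ we set
$$\cP_\la=\Pi_{\Omega(0,\la)}V(\la)\in\cD_0.$$
We write $\mathcal I$ for the derived induction from $\bB$ to $\bG$.

\subsection{Induction from the Iwahori supergroup}
\begin{lem}\label{bott}
The space $H^\bullet(\mathcal I\C_\ga)$ is finite dimensional, and its labels $\nu$ satisfy $|\nu|\le|\bar\ga|$. For $\la\in P_+$, the part of $H^\bullet(\mathcal I\C_\la)$ with labels of length $|\la|$ lies in diagonal degree $0$ and has graded character $\pi_\la\chi_\la$.
\end{lem}
\begin{proof}
Let $B\subset G$ be the negative Borel subgroup. Let $N_+$ be the quotient of the odd part of $\bG$ by that of $\bB$. The weights of $N_+^*$ are $\tau_t-\al$ for the positive short roots $\al$, and $\tau_a-\ep_i$, $\tau_b-\ep_i$. As in Lemma \ref{rank one}, we have an isomorphism of $L_0$-modules
$$H^\bullet(\mathcal I\C_\ga)\cong H^\bullet\bigl(G/B,\mathcal L(\C_\ga\otimes\Lambda N_+^*)\bigr).$$
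Filter $\Lambda N_+^*$ by lines, one for each monomial. If a monomial has label $-\beta$, then
$$\rho-\beta=\sum_{\al>0}n_\al\al,\qquad|n_\al|\le\tfrac12.$$
Here $n_\al=\frac12$ if the monomial contains none of the generators along $\al$, and $n_\al=-\frac12$ if it contains all of them. Otherwise $n_\al=0$.

By Bott's theorem, the monomial contributes $V(\nu)$ in cohomological degree $\ell(w)$ exactly when $\bar\ga+\rho-\beta=w(\nu+\rho)$. Pair this equation with $w\nu$. Since $(\rho-\beta|w\nu)\le\frac12\sum_{\al>0}|(\al|w\nu)|=(\rho|\nu)$, we obtain $|\nu|^2\le(\bar\ga|w\nu)$. Hence $|\nu|\le|\bar\ga|$, and equality forces $w\nu=\bar\ga$.

For $\ga=\la$, equality means that $\nu=\la$, $w\la=\la$ and $\rho-\beta=w\rho$. Pairing with $w\rho$ shows that the last equation holds if and only if each $n_\al$ is half the sign of $(\al|w\rho)$. So each $w$ fixing $\la$ comes from exactly one monomial. It contributes $t^{\ell'(w)}(ab)^{\ell''(w)}\chi_\la$ in diagonal degree $\ell(w)-\ell'(w)-\ell''(w)=0$. These contributions cannot cancel, because a differential changes the diagonal degree.
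\end{proof}

The functor $\mathcal I$ has finite cohomological dimension and does not lower $\deg_0$. So the analogue of \eqref{subquotient} holds for it. In particular, $\mathcal I$ sends objects of $\cD_{A_0}$ with finite support to $\cD_0$, and restriction sends objects of $\cD_0$ with finite support to $\cD_{A_0}$. In any given range of degrees, we may replace such an object by a truncation with respect to $\deg_0$. Thus the standard identities for derived induction apply to it.

\subsection{Filtration of $\cP_\la$}
Let $\fa_\bG=N'\cap\fu_0=V'[z]\oplus V[z]\oplus z^{1/2}V[z]$. It defines a normal subgroup of $\bG$.

\begin{thm}\label{filtration}
For each $\la\in P_+$, the following hold.
\begin{itemize}
\item[$(1)$] $\gch\cP_\la=P_\la$.
\item[$(2)$] The restriction of $\cP_\la$ to $\bB$ is an iterated extension of the complexes $\cE(0,\mu)$, one for each $\mu\in W\la$.
\item[$(3)$] $H^\bullet(\fa_\bG,\cP_\la)$ lies in diagonal degree $0$.
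\end{itemize}
\end{thm}
\begin{proof}
Put $\Omega=\Omega(0,\la)$. By Proposition \ref{projection}, $\gch\cP_\la$ satisfies the first condition in \eqref{symmetric characterization}. By \eqref{euler} and the Weyl integration formula, the coefficient of $\chi_\mu$ in $\gch H^\bullet(\fu_0,\cP_\la)$ is $|W|^{-1}\ct(\gch\cP_\la\cdot\chi_\mu\Delta)$. It vanishes for $\mu\in\Omega$. This proves (1).

Let $\bar\ga\in\Omega$. The tensor identity gives
$$\Ext_\bB^\bullet(\C_\ga,\cP_\la)=H^\bullet(\bG,\ \mathcal I\C_{-\ga}\otimes\cP_\la).$$
By Lemma \ref{bott}, the labels of $\mathcal I\C_{-\ga}$ lie in $\Omega$. Simple $G$-modules are self-dual, so the right side vanishes. Hence the cosupport of the restriction of $\cP_\la$ is disjoint from $\Omega$. Its cohomology with labels outside $\Omega$ consists of the extremal weight spaces of $V(\la)$. Since $\Omega=\Omega(0,\mu)$ for $\mu\in W\la$, Proposition \ref{projection} (3) proves (2).

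Put $\fa=N'\cap\n$. By (2) and Theorem \ref{purity}, $H^\bullet(\fa,\cP_\la)$ lies in diagonal degree $0$. By the Hochschild--Serre spectral sequence, $H^\bullet(\fa_\bG,\cP_\la)$ is a subquotient of $\mathrm{Sym}((\fa_\bG/\fa)^*)\otimes H^\bullet(\fa,\cP_\la)$. This proves (3).
\end{proof}

\subsection{Positivity}
\begin{thm}\label{symmetric positivity}
For each $\la\in P_+$, the series $P_\la\Theta$ and $(1-t)^{l-1}\pi_\la P_\la\Theta$ are characters of graded $G$-modules. In particular, their coefficients with respect to the $\chi_\mu$ belong to $\A_+$.
\end{thm}
\begin{proof}
We have $\gch\mathrm{Sym}(\fa_\bG^\vee)=\Theta$. By Theorem \ref{filtration}, $P_\la\Theta$ is the character of the $G$-module $H^\bullet(\fa_\bG,\cP_\la)$.

For the second series, let $V'_0$ be the zero weight space of $V'$. Let $\bB^\circ$ be the normal subgroup of $\bB$ obtained by omitting $V'_0z^0$ from the odd part. The module $Y=\ind_{\bB^\circ}^\bB\C=\Lambda(V_0')^*$ has label $0$ and diagonal degrees at most $0$, and $\gch Y=(1-t)^{l-1}$. We set
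$$M=R\ind_{\bB^\circ}^\bG\cE(0,\la)=\mathcal I(\cE(0,\la)\otimes Y).$$

If $S$ is a simple $\bG$-module with label in $\Omega=\Omega(0,\la)$, then
$$\Ext^\bullet_\bG(S,M)=\Ext_\bB^\bullet(S\otimes Y^*,\cE(0,\la))=0.$$
By Lemma \ref{bott}, the part of $H^\bullet(M)$ with labels outside $\Omega$ is that of $H^\bullet(\mathcal I(\C_\la\otimes Y))$. It has the form $V(\la)\otimes U$, where $U$ lies in diagonal degrees at most $0$ and $\gch U=(1-t)^{l-1}\pi_\la$. By Proposition \ref{projection} (3), $M$ is an iterated extension of shifts of $\cP_\la$ indexed by a basis of $U$. By Theorem \ref{filtration}, $H^\bullet(\fa_\bG,M)$ lies in diagonal degrees at most $0$, and its graded character is $(1-t)^{l-1}\pi_\la P_\la\Theta$.

It remains to exclude negative diagonal degrees. The subalgebra $\fa^\circ=\fa_\bG\cap\mathrm{Lie}\,\bB^\circ$ is admissible. Let $\overline\bG$ and $\overline\bB$ be the quotients of $\bG$ and $\bB^\circ$ by the odd normal subgroups $\fa_\bG$ and $\fa^\circ$. For a $\bB^\circ$-module $Z$ we have
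$$(\ind_{\bB^\circ}^\bG Z)^{\fa_\bG}=\ind_{\overline\bB}^{\overline\bG}(Z^{\fa^\circ}),$$
since both functors are right adjoint to restriction along $\bB^\circ\to\overline\bG$. Induction and invariants preserve injective modules. So there is a spectral sequence
$$R^j\ind_{\overline\bB}^{\overline\bG}\,H^i(\fa^\circ,\cE(0,\la))\ \Longrightarrow\ H^{i+j}(\fa_\bG,M).$$
The function $\omega$ vanishes on the weights of $\mathrm{Lie}\,\overline\bG$, so this induction preserves the grading by $\omega$. By Theorem \ref{purity}, the term on the left has $\omega=i$. It therefore contributes to diagonal degree $j\ge0$. Hence $H^\bullet(\fa_\bG,M)$ lies in diagonal degree $0$, and it is the required $G$-module.
\end{proof}

\end{document}
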